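\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\tL}{\widetilde\Lambda}

\begin{document}

\title[Local smoothing inside strictly convex surfaces]{Sharp local smoothing for the wave equation inside strictly convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Sogge's local smoothing problem for the Dirichlet wave equation on a compact surface with strictly convex boundary. For every $p\ge4$ we determine the optimal Sobolev exponent, up to the endpoint. It is the Euclidean one when $p\ge14/3$, and it is strictly larger when $4\le p<14/3$, already in the disc. The proof resembles, for the billiard flow, the multiscale scheme behind the microlocal decoupling inequalities of Iosevich--Liu--Xi and Beltran--Hickman--Sogge.
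\end{abstract}
\maketitle

\section{Introduction}

The local smoothing problem asks how much $L^p$ regularity a wave gains when it is integrated in time. In the plane, or on a closed surface $M$, the operator $e^{it\sqrt{-\Delta}}$ loses $\frac12-\frac1p$ derivatives on $L^p$, $2\le p<\infty$, at a fixed time \cite{Per,SSS}. Sogge \cite{Sog} conjectured in 1991 that for $p\ge4$ the space-time estimate
\begin{equation}\label{LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^p([0,T]\times M)}\lesssim\|(1-\Delta)^{s/2}f\|_{L^p(M)}
\end{equation}
holds whenever $s>\frac12-\frac2p$. A wave focusing at a point shows that this exponent cannot be lowered.

In the plane, the conjecture was proved by Wolff \cite{Wol} for $p>74$, by Bourgain and Demeter \cite{BD} for $p\ge6$, and by Guth, Wang and Zhang \cite{GWZ} in full. On closed surfaces, Beltran, Hickman and Sogge \cite{BHS} obtained $p\ge6$, and Gao, Liu, Miao and Xi \cite{GLMX} obtained $p\ge4$. For recent work in higher dimensions see \cite{OAI}, and for coefficients of limited regularity see \cite{RS,Rough}.

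The same question can be asked when $M$ has a boundary. A strictly convex boundary traps rays which reflect arbitrarily often in a fixed time, and the propagator is no longer a Fourier integral operator. For $L^2$ data there is a rich theory, which includes spectral cluster bounds \cite{SS,Clusters} and Strichartz estimates \cite{BSS}. Ivanovici, Lebeau and Planchon \cite{ILP}, and the same authors with Lascar \cite{ILLP}, found the sharp rate of dispersion. These results do not take advantage of $f\in L^p$. For instance, \cite{BSS} and H\"older's inequality give \eqref{LS} for $p\ge8$ and $s>1-\frac3p$, which misses Sogge's exponent by $\frac12-\frac1p$. To our knowledge, the optimal exponent in \eqref{LS} was not known for any $p\ge4$, even in the disc. We prove the following.

\begin{theorem}\label{main}
Let $M$ be a smooth compact Riemannian surface with strictly geodesically convex boundary, and let $\Delta$ be its Dirichlet Laplacian. For $4\le p\le\infty$ put
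\[
s(p)=\max\Big\{\frac12-\frac2p,\ \frac27-\frac1p\Big\}.
\]
There is $T=T(M)>0$ such that \eqref{LS} holds for all $s>s(p)$. If $s<s(p)$, then \eqref{LS} fails for every $T>0$.
\end{theorem}

Thus Sogge's exponent is correct exactly when $p\ge\frac{14}3$, and at $p=4$ there is a loss of $\frac1{28}$ of a derivative. The case $p=\infty$, interpolated with $L^2$, also gives the fixed time estimate for $s>\frac12-\frac1p$ and $0\le t\le T$. We do not treat the endpoint $s=s(p)$, the range $2<p<4$, long times, or higher dimensions.

The exponent $\frac27$ has the following origin. A wave of frequency $h^{-1}$ that meets the boundary at angle $\theta$ reflects about $N=\theta^{-1}$ times, and is built from about $\mu=\theta^3/h$ whispering gallery modes. These modes are labelled by the zeros of the Airy function. The first correction to the Bohr--Sommerfeld rule for the zeros thickens each wave front by a factor $N/\mu$. When $\theta=h^{2/7}$ the fronts fill the space between them, and reversing time produces a wave that focuses unusually well. The same threshold appears in the dispersive analysis of \cite{ILLP}, as the distance $h^{4/7}$ from the boundary below which the reflected waves overlap.

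Our method resembles in outline the proof of the microlocal decoupling inequalities of Iosevich, Liu and Xi \cite{ILX}, which in turn builds on \cite{BHS}. There one decomposes phase space by a label that is constant along geodesics, straightens the resulting tubes, rescales them parabolically, and multiplies the constants obtained at successive scales. Here the label is the action of the billiard flow, and the tube is the boundary layer around a gliding ray. At the scale of one reflection the rescaled wave is a Fourier integral operator. At the scale of $N$ reflections we decouple the modes into groups, each of which evolves by a second Fourier integral operator. Since we work down to $p=4$, the input at each scale is the estimate of \cite{GLMX} rather than \cite{BD}. The loss comes entirely from the decoupling of the modes, and it turns out to be sharp.

Section \ref{sec-dec} sets up the decomposition and states the main microlocal estimate. The parabolic rescaling is carried out in Section \ref{sec-par}, and the modes are decoupled in Section \ref{sec-modes}. We apply the estimate to the wave equation in Section \ref{sec-app} and prove sharpness in Section \ref{sec-sharp}. The parametrix used throughout is justified in Section \ref{sec-param}.

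{\bf Notation.} We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may depend on $M$, on fixed cutoffs, and on an arbitrarily small $\epsilon>0$. A term is \emph{negligible} if it is $O(h^K)$ times the $L^2$ norm of the data for every $K$, together with its derivatives. We set $\Lambda=\sqrt{-\Delta}$ and $\ell=h^{1-\epsilon}$. We embed $M$ in a closed surface $\widetilde M$, and denote the corresponding operator there by $\tL$.

\section{A microlocal decomposition at the boundary}\label{sec-dec}

Near a boundary point we use coordinates $(x,y)$, where $x$ is the signed distance to $\partial M$ and $y$ is arclength on $\partial M$. The point is the origin and $M=\{x\ge0\}$.

Let $-\omega_1>-\omega_2>\cdots$ be the zeros of $\Ai$, and let $I_k=\frac23\omega_k^{3/2}$. By the expansions of the modulus and phase of $\Ai$ \cite[\S9.8, \S9.9]{DLMF}, there is a smooth function $I(\nu)>0$ with $I(\pi k)=I_k$ and
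\begin{equation}\label{zeros}
I(\nu)=\nu-\frac\pi4+\frac5{72}\Big(\nu-\frac\pi4\Big)^{-1}+O(\nu^{-3}),\qquad\nu\to\infty,
\end{equation}
and this expansion may be differentiated. Moreover $\Ai'(-\omega_k)^{-2}$ is the value at $\nu=\pi k$ of a symbol of order $-\frac13$.

Strict convexity enters through the following theorem of Melrose and Taylor, which rests on \cite{Mel}. It is stated in \cite[Section 2]{ILLP} with parameters $(\eta,\omega)$. We use instead the frequency $\tau$ and $E=\omega\tau^{-2/3}$.

\begin{theorem}[Melrose--Taylor]\label{MT}
For $(x,y,E)$ near the origin there are smooth real functions $\Psi$ and $e>0$, and classical symbols $a_0,a_1$ of order zero in $\tau$, with $a_0$ elliptic and $a_1|_{x=0}=0$, such that the following holds. With $Z=E-xe$, we have
\[
|\nabla\Psi|^2+Z|\nabla Z|^2=1,\qquad\langle\nabla\Psi,\nabla Z\rangle=0\qquad\text{where }Z\ge0,
\]
and the function
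\begin{equation}\label{G}
G(x,y,\tau,E)=e^{i\tau\Psi}\big(a_0\Ai(-\tau^{2/3}Z)+\tau^{-1/3}a_1\Ai'(-\tau^{2/3}Z)\big)
\end{equation}
satisfies $(\Delta+\tau^2)G=O(\tau^{-\infty})$.
\end{theorem}

At $x=0$ and $E\ge0$ the eikonal equations give $\partial_x\Psi=0$ and $(\partial_y\Psi)^2=1-Ee^2$. We take $\partial_y\Psi>0$ and subtract $\Psi(0,0,E)$. Then, for $E\ge0$,
\begin{equation}\label{Psi}
\Psi=y+E\rho(y,E)+x^2\Psi_2,\quad\rho(0,E)=0,\quad\partial_y\rho(y,0)=-\tfrac12e(0,y,0)^2,
\end{equation}
with $\rho$ and $\Psi_2$ smooth. The parameter $E$ is constant along broken rays, and $G$ vanishes on the boundary when $E=E_k(\tau):=\omega_k\tau^{-2/3}$.

We multiply $G$ by a cutoff in $(x,y,E)$ equal to one near the origin. By an \emph{Airy wave} we mean a function
\begin{equation}\label{airywave}
\tau^{1/3}\int e^{i\tau(\Psi+s^3/3-sZ)}a(x,y,E,s,\tau)\,ds,
\end{equation}
where $a$ is a classical symbol of order zero with compact support in $(x,y,E,s)$. For $x\ge0$, the function $G$ is an Airy wave modulo $O(\tau^{-\infty})$. Given a second Airy wave $G^\sharp$ and $\beta_1\in C_0^\infty(0,\infty)$, define
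\begin{equation}\label{P}
\cP f(t)=\sum_{k\ge1}\int e^{it\tau}G(\cdot,\tau,E_k)\,\langle f,G^\sharp(\cdot,\tau,E_k)\rangle\,\frac{\tau^{2/3}\beta_1(h\tau)}{\Ai'(-\omega_k)^2}\,d\tau .
\end{equation}

\begin{definition}
A function $f=f_h$ on $\widetilde M$ is \emph{clear of the boundary} if, for some $c>0$, it is negligible outside the set of points of $M$ at distance at least $c\ell$ from $\partial M$.
\end{definition}

\begin{proposition}[Parametrix]\label{param}
There is $T_0>0$ with the following property. Let $\mathcal K\subset(0,\infty)$ be compact and let $\delta>0$ be small. There are $\beta_1$ and an Airy wave $G^\sharp$, whose amplitude is supported in $|x|+|y|+|E|\lesssim\delta$, such that
\[
e^{it\Lambda}f=\cP f(t)+\text{negligible},\qquad|t|\le T_0,
\]
whenever $f$ is clear of the boundary and is semiclassically microlocalized within $\delta$ of $\{x=y=\xi=0,\ \eta\in\mathcal K\}$.
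\end{proposition}

A parametrix of this kind for point sources is constructed in \cite{ILLP}. We need the form \eqref{P} for general data, and prove it in Section \ref{sec-param}.

Choose $\chi\in C_0^\infty(\frac12,2)$ with $\sum_\mu\chi(k/\mu)=1$ for $k\ge1$, where $\mu=1,2,4,\dots$. Let $\cP_\mu$ be the operator \eqref{P} with the factor $\chi(k/\mu)$ inserted. Put
\begin{equation}\label{parameters}
\theta=(h\mu)^{1/3},\qquad N=\theta^{-1},\qquad R=\min\big\{\mu,\ \max\{1,N/\mu\}\big\}.
\end{equation}
In $\cP_\mu$ we have $E_k\sim\theta^2$. Hence only $\theta\lesssim\delta^{1/2}$ occurs, and we may take $\theta$ as small as we wish.

\begin{theorem}[The main microlocal estimate]\label{micro}
For $4\le p\le\infty$,
\[
\|\cP_\mu f\|_{L^p(\R\times M)}\lesssim h^{-\epsilon}(N\mu)^{\frac12-\frac2p}R^{\frac12-\frac1p}\|f\|_{L^p(M)}.
\]
\end{theorem}

\section{Parabolic rescaling}\label{sec-par}

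\subsection{Two estimates for Fourier integral operators}
We quote two results. In both, the kernels have compact support and the amplitudes are supported at frequencies $\sim\mu$. The constants depend only on finitely many derivatives of the phase and amplitude, and on the lower bounds in the nondegeneracy conditions. In particular they are uniform over compact families.

\begin{theorem}[{\cite{GLMX}}]\label{thmA}
Let $\mathcal F=(\mathcal F_r)_{|r|\le1}$ be a Fourier integral operator from $\R^2$ to $\R^2\times\R$ such that each $\mathcal F_r$ has order zero and is associated with a local canonical graph. Assume the cinematic curvature condition: over each point of $\R^2\times\R$, the covectors of the canonical relation form a cone with one nonvanishing principal curvature. Then
$\|\mathcal Fg\|_{L^4(\R^3)}\lesssim\mu^\epsilon\|g\|_{L^4(\R^2)}$.
\end{theorem}

Cover a large annulus $\{|\zeta|\sim\mu\}\subset\R^2$ by sectors $\Gamma$ of angle $\mu^{-1/2}$, with a smooth partition of unity $\chi_\Gamma$, and put
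\[
\|g\|_*=\sup_\Gamma\|\chi_\Gamma(D)g\|_\infty .
\]
Then $\|g\|_*\lesssim\|g\|_\infty$. If $g$ has its frequencies in the annulus, then also $\|g\|_\infty\lesssim\mu^{1/2}\|g\|_*$. The next statement is the single scale form of the almost diagonality of Fourier integral operators with respect to parabolic wave packets.

\begin{theorem}[{\cite{Smi,CD,HPR}}]\label{thmB}
If $\mathcal F$ is a Fourier integral operator of order zero on $\R^2$ associated with a local canonical graph, then $\|\mathcal Fg\|_*\lesssim\|g\|_*$ for $g$ with frequencies $\sim\mu$. Moreover $\|\mathcal Fg\|_*\lesssim\|g\|_\infty$ for all $g$, and $\|\mathcal Fg\|_\infty\lesssim\mu^{1/2}\|g\|_*$ for $g$ with frequencies $\sim\mu$.
\end{theorem}

\subsection{Straightening the boundary layer}
The gliding ray is $x=0$, $t+y=\text{const}$. We regard $y$ as the evolution variable and set
\[
X=x/\theta^2,\qquad z=(t+y)/\theta^3,\qquad\lambda=\theta^3\tau .
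\]
Then $\lambda\sim\mu$ and $dt\,dx\,dy=\theta^5dX\,dz\,dy$. On the initial surface $t=0$ we have $y=\theta^3z$ and $dx\,dy=\theta^5dX\,dz$. Since the factors $\theta^5$ agree, we compute all spatial norms with respect to $dX\,dz$. Put
\[
\cE=\cE(\lambda,I)=\Big(\frac{3I}{2\lambda}\Big)^{2/3},\qquad
S(y,\lambda,I)=N\lambda\,\cE\,\rho(y,\theta^2\cE).
\]
Thus $E_k=\theta^2\cE(\lambda,I_k)$, and $S$ is homogeneous of degree one in $(\lambda,I)$. By \eqref{Psi} and \eqref{airywave},
$e^{it\tau}G=\lambda^{-1/6}e^{i(z\lambda+S)}A$, where
\begin{equation}\label{A}
A(X,y,\lambda,I)=\lambda^{1/2}\int e^{i\lambda(\theta X^2\Psi_2+s^3/3-s(\cE-Xe))}a\,ds .
\end{equation}
Here $\Psi_2$, $e$ and $a$ are evaluated at $(\theta^2X,y,\theta^2\cE)$, and $a$ also at $\theta s$. We define $A^\sharp$ from $G^\sharp$ in the same way, absorbing the Riemannian density. Then $u=\cP_\mu f$ is given by
\begin{align}
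u(y)(X,z)&=\sum_k\int e^{i(z\lambda+S(y,\lambda,I_k))}A(X,y,\lambda,I_k)\,g_k(\lambda)\,d\lambda,\label{u}\\
g_k(\lambda)&=c(\lambda,\pi k)\iint e^{-i(z'\lambda+S(y',\lambda,I_k))}\,\overline{A^\sharp(X',y',\lambda,I_k)}\,f\,dX'dz',\label{g}
\end{align}
where $y'=\theta^3z'$. The factor $c=\lambda^{1/3}\Ai'(-\omega_k)^{-2}\chi(k/\mu)\beta_1(\lambda/\mu)$ is a symbol of order zero supported in $\lambda\sim\nu\sim\mu$.

We compare $u$ with the function obtained on replacing the Airy profile $A$ by an exponential. With $\T=\R/2\mathbb Z$, let
\begin{equation}\label{U}
U(y)(z,\varphi)=\sum_ke^{i\pi k\varphi}\int e^{i(z\lambda+S(y,\lambda,I_k))}g_k(\lambda)\,d\lambda,\qquad(z,\varphi)\in\R\times\T .
\end{equation}
The variable $\varphi$ records the position of a ray between two reflections. The norm $\|U(y)\|_*$ refers to the periodic extension to $\R^2$.

\subsection{Small scale estimates}
Over one reflection, $u$ and $U$ are related by Fourier integral operators.

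\begin{lemma}\label{small}
{\rm(a)} For every $y_1$,
\[
\frac1\theta\int_{|y-y_1|\le\theta}\|u(y)\|_4^4\,dy\lesssim\mu^\epsilon\|U(y_1)\|_4^4,
\qquad\|u(y_1)\|_\infty\lesssim\mu^{1/2}\|U(y_1)\|_* .
\]
{\rm(b)} If $f$ is supported in $|y-y_0|\le\theta$, then
\[
\frac1\theta\int_{|y-y_0|\le\theta}\|U(y)\|_4^4\,dy\lesssim\mu^\epsilon\|f\|_4^4,
\qquad\|U(y_0)\|_*\lesssim\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
(a) Write $y=y_1+\theta r$ with $|r|\le1$. Up to a constant, $u(y)$ is obtained by integrating the periodic function $U(y_1)$ over $(z',\varphi)\in\R^2$ against the kernel
\begin{equation}\label{kernel}
\iint e^{i((z-z')\lambda-\varphi\nu+S(y,\lambda,I(\nu))-S(y_1,\lambda,I(\nu)))}A(X,y,\lambda,I(\nu))\,\tilde c(\lambda,\nu)\,d\lambda\,d\nu,
\end{equation}
where $\tilde c$ is a cutoff to $\lambda\sim\nu\sim\mu$ equal to one on the support of $c$.

Insert \eqref{A}. If $X+s^2$ exceeds a large constant, the $s$ derivative of the phase is $\gtrsim\mu(X+s^2)$. If $X+s^2$ is bounded and $|z-z'|+|\varphi|$ is large, the phase is nonstationary in $(\lambda,\nu)$. Integrating by parts, these regions contribute a kernel bounded by
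\[
C_K\,\mu^{-K}(1+X+|z-z'|+|\varphi|)^{-K},
\]
which is harmless. When $\mu$ is bounded, the whole kernel is of this type. So we may assume that $\mu$ is large, that $X$, $s$, $\varphi$ are bounded, and that $z,z'$ lie in a common interval of bounded length. The estimates on such intervals can then be summed.

By \eqref{zeros}, $I(\nu)-\nu$ is a symbol of order zero. Replacing $I(\nu)$ by $\nu$ in the phase therefore multiplies the amplitude by a symbol of order zero. The phase becomes homogeneous of degree one in the three variables $(\lambda,\nu,\lambda s)$. In these variables the amplitude has order $-\frac12$, so for fixed $r$ the operator has order zero.

The phase depends smoothly on $y_1$ and $\theta$, up to and including $\theta=0$. By \eqref{Psi}, at $\theta=0$ it equals
\begin{equation}\label{limit}
(z-z')\lambda-\varphi\nu+\lambda\big(s^3/3-s\cE+se_1X-\tfrac12e_1^2r\cE\big),
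\end{equation}
where $e_1=e(0,y_1,0)$ and $\cE=\cE(\lambda,\nu)$. This phase is nondegenerate. On its critical set
\[
s^2=\cE-e_1X,\qquad\varphi=-(s+\tfrac12e_1^2r)\,\cE^{-1/2},
\]
and $z-z'$ is determined by the other variables. The covector dual to $(z,X,r)$ is
\[
(\zeta_z,\zeta_X,\zeta_r)=(\lambda,\ \lambda e_1s,\ -\tfrac12\lambda e_1^2\cE).
\]
For fixed $r$, both $(z,X,\zeta_z,\zeta_X)$ and $(z',\varphi,\lambda,\nu)$ are coordinates on the critical set, so we have a canonical graph. Furthermore
\[
\zeta_r=-\tfrac12\big(\zeta_X^2/\zeta_z+e_1^3X\zeta_z\big),
\]
which defines a curved cone. These properties are stable, so they hold uniformly for small $\theta$. Theorems \ref{thmA} and \ref{thmB} now give (a).

(b) Write $y=y_0+\theta r$. By \eqref{g} and Poisson summation, $U(y)$ is the periodization in $\varphi$ of a function on $\R^2$. That function is obtained from $f$ through the adjoint of a kernel \eqref{kernel}, with $A^\sharp,c$ in place of $A,\tilde c$, and with $(y',y)$ in place of $(y,y_1)$, where $y'=\theta^3z'$. We localize as in (a). On a bounded interval of $z'$ we have
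\[
(y'-y)/\theta=r_0-r+\theta^2(z'-z'_0)
\]
for some $|r_0|\le1$. Thus, at $\theta=0$, the phase is the negative of \eqref{limit} with $r_0-r$ in place of $r$ and the roles of $z,z'$ exchanged. For fixed $r$ we again have a canonical graph. The covectors dual to $(z,\varphi,r)$ are $(\lambda,\nu,-\frac12e_1^2\lambda\cE)$. Since $\lambda\cE=\lambda^{1/3}(3\nu/2)^{2/3}$ has a Hessian of rank one, this cone is curved. Theorems \ref{thmA} and \ref{thmB} give (b).
\end{proof}

\section{Decoupling the modes and proof of Theorem \ref{micro}}\label{sec-modes}

Fix $y_*$ and put $S_*(y,\lambda,I)=S(y,\lambda,I)-S(y_*,\lambda,I)$. If $U(y_*)=\sum_ke^{i\pi k\varphi}v_k(z)$, then
\[
U(y)=\sum_ke^{i\pi k\varphi}v_k(y,z),\qquad v_k(y,\cdot)=e^{iS_*(y,D_z,I_k)}v_k .
\]
The phase is homogeneous in $(\lambda,I_k)$, but the frequency dual to $\varphi$ is $\pi k$. The mismatch between $I_k$ and $\pi k$ is the source of the factor $R$. Throughout this section $y$ ranges over the fixed coordinate interval.

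\subsection{The homogeneous evolution}
Let $\mathbb M_\varphi$ denote the mean value over $\varphi\in\R$.

\begin{lemma}\label{hom}
For finitely many real numbers $J_k\sim\mu$ and functions $w_k(z)$ with frequencies $\lambda\sim\mu$,
\[
\int\mathbb M_\varphi\Big\|\sum_ke^{iJ_k\varphi}e^{iS_*(y,D_z,J_k)}w_k\Big\|_{L^4_z}^4dy
\lesssim h^{-\epsilon}\,\mathbb M_\varphi\Big\|\sum_ke^{iJ_k\varphi}w_k\Big\|_{L^4_z}^4 .
\]
\end{lemma}

\begin{proof}
Let $V(y)$ be the Fourier multiplier on $\R^2$ with symbol $e^{iS_*(y,\lambda,I)}$, smoothly cut off to $\lambda\sim I\sim\mu$. Dilate $(z,\varphi)$ by the factor $N$. Then $V$ becomes a Fourier integral operator at frequency $N\mu\lesssim h^{-1}$, with time variable $y$, and its kernel decays rapidly beyond distance $O(1)$. Its cone is the graph of $\lambda\cE\,\partial_y\rho(y,\theta^2\cE)$. By \eqref{Psi}, this is a small smooth perturbation of $-\frac12e^2\lambda\cE$, so it is curved. Theorem \ref{thmA}, summed over unit squares, gives
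\[
\int\|V(y)g\|_{L^4(\R^2)}^4\,dy\lesssim h^{-\epsilon}\|g\|_{L^4(\R^2)}^4 .
\]
Apply this to $g=1_{|\varphi|\le L}\sum_ke^{iJ_k\varphi}w_k$, divide by $L$, and let $L\to\infty$.
\end{proof}

\subsection{Groups of modes}
Let $R_1=\max\{1,N/\mu\}$, so that $R=\min\{\mu,R_1\}$. Suppose for the moment that $R_1\le\mu$. Then $\mu\ge N^{1/2}$ is large. Split the range $\nu\sim\mu$ into $O(R_1^{1/2})$ intervals of length $L=\mu R_1^{-1/2}\ge1$, with a smooth partition of unity $\psi_j(\nu)$. Let $J_j(\nu)$ be the linear Taylor polynomial of $I(\nu)$ at the center of the $j$th interval. By \eqref{zeros}, near that interval
\[
|\partial_\nu^b(I-J_j)|\lesssim\mu^{-3}L^{2-b}\le N^{-1}L^{-b},\qquad b\ge0 .
\]
Since $\partial_IS_*$ is $N$ times a symbol of order zero, on the frequency support of $\psi_j(D_\varphi)U$ we can write
\begin{equation}\label{factor}
e^{iS_*(y,\lambda,I(\nu))}=m_j(y,\lambda,\nu)\,e^{iS_*(y,\lambda,J_j(\nu))}.
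\end{equation}
Here $m_j$ is supported in a $\mu\times L$ rectangle and $|\partial_\lambda^a\partial_\nu^bm_j|\lesssim\mu^{-a}L^{-b}$. In particular $m_j(y,D)$ is bounded on every $L^p$, uniformly in $j$ and $y$.

\begin{lemma}\label{long4}
We have $\displaystyle\int\|U(y)\|_4^4\,dy\lesssim h^{-\epsilon}R\,\|U(y_*)\|_4^4$.
\end{lemma}

\begin{proof}
Suppose first that $R_1\le\mu$, and put $U_j=\psi_j(D_\varphi)U$. Interpolation between $L^2$ and $L^\infty$ gives the flat decoupling inequality and its companion,
\[
\|U(y)\|_4^4\lesssim R_1\sum_j\|U_j(y)\|_4^4,\qquad\sum_j\|U_j(y_*)\|_4^4\lesssim\|U(y_*)\|_4^4 .
\]
By \eqref{factor}, in estimating $U_j(y)$ we may replace $I_k$ by $J_j(\pi k)$. As $J_j$ is affine, replacing $e^{i\pi k\varphi}$ by $e^{iJ_j(\pi k)\varphi}$ is a dilation and a modulation in $\varphi$, which do not change mean values. Lemma \ref{hom} therefore gives $\int\|U_j(y)\|_4^4\,dy\lesssim h^{-\epsilon}\|U_j(y_*)\|_4^4$. This proves the lemma when $R=R_1$.

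It remains to prove the bound with $\mu$ in place of $R$. Apply Lemma \ref{hom} with $J_k=I_k$ and $w_k=\pm v_k$, and average over the signs. Khintchine's inequality on both sides gives
\[
\int\Big\|\Big(\sum_k|v_k(y,\cdot)|^2\Big)^{1/2}\Big\|_4^4dy\lesssim h^{-\epsilon}\Big\|\Big(\sum_k|v_k|^2\Big)^{1/2}\Big\|_4^4 .
\]
By Bernstein's inequality on $\T$, the left side is $\gtrsim\mu^{-1}\int\|U(y)\|_4^4\,dy$. By H\"older's inequality on $\T$, the right side is $\lesssim h^{-\epsilon}\|U(y_*)\|_4^4$.
\end{proof}

\begin{lemma}\label{longinf}
We have $\|U(y)\|_*\lesssim(NR)^{1/2}\|U(y_*)\|_*$ for every $y$.
\end{lemma}

\begin{proof}
Let $\tilde\chi_\Gamma$ be a slightly enlarged cutoff to a sector $\Gamma$ in $\lambda\sim\nu\sim\mu$. It suffices to bound the multiplier $\tilde\chi_\Gamma e^{iS_*(y,\lambda,I(\nu))}$ on $L^\infty(\R\times\T)$.

Suppose that $R_1\le\mu$. Since $J_j(\nu)=\nu+O(1)$, the set $\Gamma$ lies in a sector of angle $O(\mu^{-1/2})$ in the variables $(\lambda,J_j)$. Cut that sector into $O(N^{1/2})$ sectors of angle $(N\mu)^{-1/2}$. On each of them the homogeneous phase $S_*$ differs from a linear function by $O(1)$, with the corresponding bounds for derivatives. So each piece has a kernel of $L^1$ norm $O(1)$. Using \eqref{factor} and summing over the pieces and over $j$, we get the bound $N^{1/2}R_1^{1/2}$.

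In general, let $K$ be the kernel of the multiplier on $\R\times\T$. On $\Gamma$ the ratio $I(\nu)/\lambda$ varies by $O(\mu^{-1/2})$. Hence $\partial_\lambda S_*=-z_\Gamma+O(N\mu^{-1/2})$ for some number $z_\Gamma$. By Plancherel's theorem,
\[
\|K\|_2\lesssim\mu^{3/4},\qquad\|(z-z_\Gamma)K\|_2\lesssim N\mu^{-1/2}\mu^{3/4}.
\]
The Cauchy--Schwarz inequality gives $\|K\|_1\lesssim(N\mu^{-1/2})^{1/2}\mu^{3/4}=(N\mu)^{1/2}$.
\end{proof}

\subsection{Multiplying the constants}
\begin{proof}[Proof of Theorem \ref{micro}]
We first note that the kernel of $\cP_\mu$ is negligible unless $|t+y-y'|\lesssim\theta$. Indeed, the region $X+s^2\ge\theta^{-1}$ in \eqref{A} is negligible by integration by parts in $s$, because $\mu/\theta\ge h^{-1/3}$. The same is true for $A^\sharp$. In the remaining region, the $\lambda$ derivative of the total phase in \eqref{u} and \eqref{g} is $z-z'+O(\theta^{-3/2})$. If $|z-z'|\ge C\theta^{-2}$, each integration by parts in $\lambda$ gains $(\mu|z-z'|)^{-1}\le h^{2/3}$.

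Consequently the pieces of $f$ on strips $|y-y_0|\le\theta$ produce waves with bounded overlap, and we may assume that $f$ is supported in one strip. By Lemma \ref{small}(b) there is $y_*$ with $\|U(y_*)\|_4^4\lesssim\mu^\epsilon\|f\|_4^4$. Integrate Lemma \ref{small}(a) in $y_1$ and apply Lemma \ref{long4}. This gives
\[
\int\|u(y)\|_4^4\,dy\lesssim\mu^\epsilon\int\|U(y_1)\|_4^4\,dy_1\lesssim h^{-3\epsilon}R\,\|f\|_4^4 .
\]
Similarly, Lemmas \ref{small} and \ref{longinf}, with $y_*=y_0$, give
\[
\|u(y)\|_\infty\lesssim\mu^{1/2}\|U(y)\|_*\lesssim(N\mu R)^{1/2}\|f\|_\infty .
\]
These are the cases $p=4$ and $p=\infty$. The others follow by interpolation.
\end{proof}

\section{Application to the wave equation}\label{sec-app}

Let $\beta\in C_0^\infty(0,\infty)$. We shall show that, for some $T>0$ and all $\epsilon>0$,
\begin{equation}\label{dyadic}
\|e^{it\Lambda}\beta(h\Lambda)f\|_{L^p([-T,T]\times M)}\lesssim h^{-s(p)-\epsilon}\|f\|_{L^p(M)} .
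\end{equation}
We use two standard facts about $e^{ir\Lambda}m(h\Lambda)$ for $m\in C_0^\infty(0,\infty)$. By finite speed of propagation, its kernel is negligible at distances greater than $|r|+h^{1-\epsilon/2}$. By the heat kernel bound, its $L^2\to L^\infty$ norm is $O(h^{-1})$. In particular $m(h\Lambda)$ has norm $O(h^{-\epsilon})$ on every $L^p$. Summation over dyadic $h$ then shows that \eqref{dyadic} implies \eqref{LS} for $s>s(p)$. Conversely, \eqref{LS} implies the estimate \eqref{dyadic} on $[0,T]$ with $s$ in place of $s(p)$.

\subsection{Moving the data away from the boundary}
Let $\Pi$ be multiplication by the indicator function of $\{x<\ell\}$. Let $\tilde\beta\in C_0^\infty(0,\infty)$ equal one on the support of $\beta$, and put $t_0=h^{1-6\epsilon}$.

\begin{lemma}\label{layer}
For every $g\in L^2(M)$ there is $r\in[0,t_0]$ such that $\|\Pi e^{ir\Lambda}\tilde\beta(h\Lambda)g\|_2\lesssim h^\epsilon\|g\|_2$.
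\end{lemma}

\begin{proof}
Let $\|g\|_2=1$, $w=e^{it\Lambda}\tilde\beta(h\Lambda)g$ and $\ell_1=h^{1-2\epsilon}$. Let $V$ be the vector field $\arctan(x/\ell_1)\partial_x$, cut off to a collar of the boundary. Both $V$ and $w$ vanish on $\partial M$, so the Morawetz identity has no boundary term:
\[
\frac d{dt}\operatorname{Re}\big\langle\partial_tw,\,Vw+\tfrac12(\operatorname{div}V)w\big\rangle
=-\operatorname{Re}\int\langle\nabla_{\nabla w}V,\nabla\bar w\rangle+\frac14\int(\Delta\operatorname{div}V)|w|^2 .
\]
The quantity differentiated on the left is $O(h^{-2})$. The first integrand on the right is at least
\[
\tfrac12\ell_1^{-1}1_{x<\ell_1}|\partial_xw|^2-C|\nabla w|^2,
\]
and $\Delta\operatorname{div}V=O(\ell_1^{-3})$. Hence
\[
\int_0^{t_0}\!\!\int_{x<\ell_1}|\partial_xw|^2\lesssim\ell_1h^{-2}+t_0\ell_1^{-2}.
\]
By the Dirichlet condition, $\|\Pi w\|_2^2\lesssim\ell^2\int_{x<\ell}|\partial_xw|^2$. Therefore $\int_0^{t_0}\|\Pi w\|_2^2\,dt\lesssim h^{2\epsilon}t_0$.
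\end{proof}

Put $f_0=f$ and $f_j=e^{ir_j\Lambda}\tilde\beta(h\Lambda)\Pi f_{j-1}$, where $r_j$ is given by Lemma \ref{layer} for $g=\Pi f_{j-1}$. With $t_j=r_1+\dots+r_j$ for $j\ge1$, and no time shift for $j=0$, we have
\[
e^{it\Lambda}\beta(h\Lambda)f=\sum_{j=0}^{J}e^{i(t-r_1-\dots-r_j)\Lambda}\beta(h\Lambda)(1-\Pi)f_j+e^{i(t-t_J)\Lambda}\beta(h\Lambda)\Pi f_J .
\]
Take $J=\lceil10/\epsilon\rceil$. Then $\|\Pi f_J\|_2\lesssim h^{10}\|f\|_2$, so the last term is acceptable. With the $r_j$ fixed, the linear map $f\mapsto f_j$, $j\ge1$, is bounded on $L^2$. It has $L^2\to L^\infty$ norm $O(h^{-1})$, and it is local at scale $Jt_0$ up to a negligible error. So its norm on $L^p$, $p\ge2$, is $O(t_0/h)=O(h^{-6\epsilon})$. Since $\epsilon$ is arbitrary, it suffices to prove \eqref{dyadic} for $f$ supported at distance at least $\ell$ from the boundary.

For such $f$, finite speed of propagation shows that $\beta(h\Lambda)f$ and $\beta(h\tL)f$ differ by a negligible term. We apply a semiclassical pseudodifferential partition of unity on $\widetilde M$. Its terms are bounded on $L^p$ and local at scale $\ell$. Thus we are reduced to estimating $u=e^{it\Lambda}f$, where $f$ is clear of the boundary and is microlocalized near a compact part of a single ray in $T^*M\setminus0$. For these $f$ the difference $\Lambda f-\tL f$ is also negligible. By compactness, $T$ may depend on the direction. By complex conjugation, we need only consider $t\ge0$.

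\subsection{Interior and transversal waves}
Let $u^0=e^{it\tL}f$. By Theorems \ref{thmA} and \ref{thmB} and interpolation, $u^0$ satisfies the desired estimate for small $T$, with exponent $\frac12-\frac2p$. The same is true of $e^{it\tL}\mathcal Rf$, whenever $\mathcal R$ is a Fourier integral operator of order zero associated with a canonical graph. If $f$ is microlocalized over an interior point, then $u=u^0$ for small $t$, up to a negligible error.

Suppose that $f$ is microlocalized near a boundary covector with $\xi\ne0$. The Lax parametrix for $u^0$ has phase $\phi(t,x,y,\xi,\eta)-x'\xi-y'\eta$. At $x=0$ we have $\partial_\xi\phi=t\gamma$, where $\gamma$ is smooth and does not vanish for small $t$. Since $x'\gtrsim\ell$, integration by parts in $\xi$ shows that $u^0|_{x=0}$ is negligible when $t\gamma\le0$. If $\gamma<0$, it follows that $u-u^0$ is negligible for $0\le t\le T$.

If $\gamma>0$, geometric optics provides the reflected wave $u^1=e^{it\tL}\mathcal Rf$, with $\mathcal R$ as above, which has the same boundary values as $u^0$ for $|t|\le T$. When the microsupport of $f$ is small, the rays of $u^1$ lie outside $M$ at time $-T$. Its boundary values are negligible for $-T\le t\le0$. By the energy inequality, the Cauchy data of $u^1$ in $M$ at time zero are negligible. Hence $u=u^0-u^1$ for $0\le t\le T$, up to a negligible error, and the estimate follows.

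\subsection{Glancing waves}
\begin{proof}[Proof of the estimate in Theorem \ref{main}]
It remains to consider boundary covectors with $\xi=0$. After reversing $y$ if necessary, Proposition \ref{param} applies, and $u$ is the sum of $O(\log h^{-1})$ terms $\cP_\mu f$. Write $\mu=h^{-m}$ with $0\le m\le1$. Then $N=h^{-(1-m)/3}$, and the constant in Theorem \ref{micro} is $h^{-\epsilon-F(m)}$, where
\[
F(m)=\Big(\frac12-\frac2p\Big)\frac{1+2m}3+\Big(\frac12-\frac1p\Big)\min\Big\{m,\ \max\Big\{0,\frac{1-4m}3\Big\}\Big\}.
\]
The function $F$ is piecewise linear, with corners at $\frac17$ and $\frac14$. Its values at $m=0,\frac17,\frac14,1$ are
\[
\frac13\Big(\frac12-\frac2p\Big),\qquad\frac27-\frac1p,\qquad\frac12\Big(\frac12-\frac2p\Big),\qquad\frac12-\frac2p .
\]
Thus $F\le s(p)$ for $p\ge4$, and \eqref{dyadic} follows.
\end{proof}

\section{Sharpness}\label{sec-sharp}

The condition $s\ge\frac12-\frac2p$ is given by the usual focusing example in the interior of $M$; see \cite{Sog,BHS}. We prove that $s\ge\frac27-\frac1p$ is also necessary. Take
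\[
\mu=h^{-1/7},\qquad\theta=h^{2/7},\qquad N=\mu^2,
\]
and use the variables and norms of Section \ref{sec-par}, omitting the cutoff $\chi(k/\mu)$. Let $\Phi\ne0$ be a Schwartz function whose Fourier transform is supported in $[1,2]^2$, and let
\[
f_0=\mu\,\Phi(\mu(X-1),\mu z),\qquad z=y/\theta^3,
\]
cut off to the coordinate patch. Then $\|f_0\|_2\sim1$, and $f_0$ satisfies the hypotheses of Proposition \ref{param}. Fix $T'=\frac12\min\{T,T_0\}$ and put $w(t)=e^{i(t-T')\Lambda}f_0$.

\subsection{The wave near its focus}
We claim that
\begin{equation}\label{focus}
\|w(t)\|_{p'}\lesssim\mu^{-(1-2/p)}\qquad\text{for }|t-T'|\le h/\theta^2=\mu^{-3}.
\end{equation}
In the original variables, the frequencies of $f_0$ lie in a $\theta h^{-1}\times h^{-1}$ box, within angle $O(\theta)$ of $\zeta_0=(0,1)$. Let $r=t-T'$. The Lax phase $\phi(r,\cdot,\zeta)$ on $\widetilde M$ differs on this box from $\nabla_\zeta\phi(r,\cdot,\zeta_0)\cdot\zeta$ by $O(|r|\theta^2/h)=O(1)$, with the corresponding bounds for derivatives. Hence $e^{ir\tL}f_0$ is dominated by a rapidly decreasing bump of the same size as $f_0$, composed with the diffeomorphism $\nabla_\zeta\phi(r,\cdot,\zeta_0)$.

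This diffeomorphism changes $x$ by $O(r^2)=O(\theta^3)$. The bump has width $\theta^2/\mu$ in $x$ and lies at distance $\theta^2$ from the boundary. So the free wave is negligible on the boundary and agrees with $w$ in $M$. This proves \eqref{focus}.

\subsection{The wave at time zero}
\begin{lemma}\label{spread}
We have $\|w(0)\|_3\lesssim N^{-1/6}$.
\end{lemma}

\begin{proof}
We first compute the coefficients \eqref{g} of $f_0$, expanding the phase about $X'=1$, $z'=0$. The $X'$ integral is negligible unless $s\sim1$ in \eqref{A}. The $s$ integral is then negligible unless $\cE-e\sim1$. In this region the integration in $(X',z')$ yields $\mu^{-1}$ times a symbol, and the phase has a nondegenerate critical point at $s=(\cE-e)^{1/2}$. Therefore, up to a negligible error,
\[
g_k(\lambda)=\mu^{-1}e^{iS_0(\lambda,I_k)}B(\lambda,I_k).
\]
Here $B$ is a symbol of order zero supported in $\lambda\sim I\sim\mu$. The real phase $S_0$ is homogeneous of degree one, with bounded derivatives on the unit sphere.

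By Proposition \ref{param}, $w(0)$ is given by \eqref{u} with $y=T'+\theta^3z$. It is negligible unless $X\lesssim1$ and $|z|\lesssim N$. In that region $y=T'+O(\theta^2)$, so $|\rho(y,\cdot)|\sim1$. Substitute $\lambda=\upsilon I_k$. By homogeneity the phase $z\lambda+S+S_0$ becomes $I_k\Theta(\upsilon)$, where $\Theta$ does not depend on $k$ or $X$. Its main part is
\[
z\upsilon+(3/2)^{2/3}N\rho(y,0)\,\upsilon^{1/3},
\]
so $|\Theta''|\sim N$. We may assume that there is a critical point $\upsilon_*\sim1$, since otherwise the integral is negligible. The critical value $b=\Theta(\upsilon_*)$ satisfies $|b|\sim N$.

By \eqref{G}, the $j$th derivative of $A$ in $\upsilon$ is $O(\mu^{1/6+j})$. The large parameter is $N\mu=\mu^3$, so successive terms in the stationary phase expansion gain a factor $\mu^{-1}$. Summing the errors over the $O(\mu)$ values of $k$, we obtain
\begin{equation}\label{sum}
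w(0)=\mu^{-3/2}\sum_ke^{ibI_k}A(X,y,\upsilon_*I_k,I_k)\,\widetilde B(I_k)+O(\mu^{-4/3}),
\end{equation}
where $\widetilde B$ is a symbol of order zero supported in $I\sim\mu$.

At $\lambda=\upsilon_*I$, the quantity $Z_*=\cE-Xe$ does not depend on $I$, and $\partial_XZ_*\sim-1$. The argument of the Airy function in $A$ is $-(\upsilon_*I)^{2/3}Z_*$. By the asymptotics of $\Ai$ and $\Ai'$, the product $A\widetilde B$ is a sum of at most two terms $e^{ib'I}\alpha(I)$. In each, $b'=O(1)$ is real, and $\alpha$ has supremum and total variation $O(|Z_*|^{-1/4})$.

By \eqref{zeros},
\[
(b+b')I_k=(b+b')\Big(\pi(k-\tfrac14)+\frac5{72\pi(k-\frac14)}\Big)+O(\mu^{-1}).
\]
The main term has second derivative in $k$ of size $N\mu^{-3}=\mu^{-1}$. By van der Corput's second derivative test, the corresponding exponential sum over any interval of $k\sim\mu$ is $O(\mu^{1/2})$. The error $O(\mu^{-1})$ changes such a sum by $O(1)$. Partial summation in \eqref{sum} gives
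\[
|w(0)|\lesssim\mu^{-1}\big(1+|Z_*|^{-1/4}\big).
\]
Since $|Z_*|^{-3/4}$ is integrable in $X$, we conclude that $\|w(0)\|_3^3\lesssim\mu^{-3}N=N^{-1/2}$.
\end{proof}

\begin{proof}[Proof of the necessary condition in Theorem \ref{main}]
Since $\|w(0)\|_2\sim1$, Lemma \ref{spread} and H\"older's inequality give
\[
\|w(0)\|_{p'}\gtrsim N^{\frac12-\frac1p}=\mu^{1-2/p}.
\]
Choose $\beta$ equal to one near the frequencies of $f_0$. Let $C(h)$ be the norm of $e^{it\Lambda}\beta(h\Lambda)$ from $L^p(M)$ to $L^p([0,T]\times M)$. For every $f$ and $t$ we have, up to a negligible error,
\[
\langle f,w(0)\rangle=\langle e^{it\Lambda}\beta(h\Lambda)f,w(t)\rangle .
\]
Average over $|t-T'|\le\mu^{-3}$, use \eqref{focus}, and take the supremum over $\|f\|_p=1$. This gives
\[
\mu^{1-2/p}\lesssim C(h)\,\mu^{3/p}\mu^{-(1-2/p)} .
\]
Hence $C(h)\gtrsim\mu^{2-7/p}=h^{-(\frac27-\frac1p)}$, and \eqref{LS} forces $s\ge\frac27-\frac1p$.
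\end{proof}

\section{Proof of Proposition \ref{param}}\label{sec-param}

We turn the data into a source supported away from the boundary, and solve the inhomogeneous problem by conjugation to a model. In this section $\hbar=1/\tau\sim h$, and $(X,Y)$ are new variables with dual variables $(\Xi,E)$.

\subsection{Conjugation to a model}
Let
\[
P=\hbar^2\Delta+1,\qquad H=\hbar^2D_X^2+X,\qquad P_0=H-\hbar D_Y .
\]
Writing $\hat v(X,E)=\int e^{-iYE/\hbar}v(X,Y)\,dY$, define
\[
\cW v(x,y)=\frac1{2\pi\hbar}\int e^{i\Psi/\hbar}\big((a_0+a_1\hbar\partial_X)\hat v\big)(xe,E)\,dE,
\]
with the cutoff that we placed on $G$. We work in the region where this cutoff equals one. The operator $\cW$ maps
\[
G_0=e^{iYE/\hbar}\Ai(\hbar^{-2/3}(X-E))
\]
to $G$. The values of $\cW v$ for $x\ge0$ involve only the values of $v$ for $X\ge0$. Since $a_1|_{x=0}=0$, the function $\cW v$ vanishes at $x=0$ if $v$ vanishes at $X=0$. On functions with $\Xi$ small, $\cW$ is a semiclassical Fourier integral operator with phase $\Psi+\Xi xe-X\Xi-YE$. By \eqref{Psi} it is elliptic and associated with a canonical graph. By the eikonal equations, this graph matches the characteristic sets of $P_0$ and $P$.

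Apply $P$ under the integral sign, and eliminate the second and third derivatives in $X$ by means of $\hbar^2\partial_X^2\hat v=-Z\hat v-(H-E)\hat v$. The result is
\begin{equation}\label{intertwine}
P\cW=\cW'P_0+\cW'',
\end{equation}
where $\cW'$ and $\cW''$ have the same form as $\cW$, with other classical symbols. The operator $\cW'$ is elliptic, since its leading coefficient is $-|\nabla Z|^2a_0$ at the origin.

Applying \eqref{intertwine} to $G_0$ shows that $\cW''G_0=O(\hbar^\infty)$. For $Z>0$ the Airy function is a sum of two different oscillations. Hence all terms in the expansions of both symbols of $\cW''$ vanish for $Z>0$. By smoothness, these symbols are $O(\hbar^K+\max\{0,-Z\}^K)$ for every $K$.

\subsection{The source}
Let $u=e^{it\Lambda}f$ and $u^0=e^{it\tL}f$. Choose a smooth $\kappa$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $\ell'$ be a small multiple of $\ell$, and put
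\[
F=(\partial_t^2-\Delta)\big(\kappa(t/\ell')u^0\big).
\]
The function $F$ is supported in $|t|\le\ell'$. For these times $F$ is clear of the boundary, and $u-u^0$ is negligible. So $u=u^+-u^-$, where $u^+=\kappa(t/\ell')u$ and $u^-=(\kappa(t/\ell')-1)u$ are, up to negligible errors, the forward and backward Dirichlet solutions with source $F$.

The Fourier transform of $F$ in time is
\begin{equation}\label{Fhat}
F_\tau=i(\tau+\tL)\,m(\ell'(\tau-\tL))f,\qquad m=\widehat{\kappa'},\quad m(0)=1 .
\end{equation}
It is negligible unless $\tau\sim h^{-1}$, which allows us to insert a cutoff $\beta_1(h\tau)$. It is microlocalized where $f$ is, and within $h^{\epsilon/2}$ of the characteristic set of $P$.

Let $\mathcal V$ be a microlocal inverse of $\cW'$, and set
\[
Q_\tau=-(2\pi\tau^2)^{-1}\mathcal VF_\tau .
\]
We may take $\mathcal V$ to be $(\cW')^*$ composed with a pseudodifferential operator. As $e>0$, the function $Q_\tau$ is negligible for $X\le c\ell$. It is microlocalized where $X,Y,\Xi,E$ are $O(\delta)$. By Egorov's theorem, it is also microlocalized in $|\Xi^2+X-E|\lesssim h^{\epsilon/2}$.

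The Dirichlet realization of $H$ on $X>0$ has eigenvalues $E_k$ and orthonormal eigenfunctions
\[
e_k(X)=\hbar^{-1/3}\Ai(\hbar^{-2/3}X-\omega_k)/\Ai'(-\omega_k).
\]
The functions
\begin{equation}\label{vpm}
v_\tau^\pm(Y)=\mp\frac i\hbar\int_{\pm(Y-Y')>0}\sum_ke^{i(Y-Y')E_k/\hbar}\langle Q_\tau(Y'),e_k\rangle\,e_k\,dY'
\end{equation}
solve $P_0v_\tau^\pm=Q_\tau$ on $X>0$ with the Dirichlet condition. By ellipticity, the terms with $E_k\ge C\delta$ are negligible. Since $\cW$ sees only a bounded range of $Y$, we may cut off $v_\tau^\pm$ outside that range.

On the set $X-E\ge Ch^{\epsilon/2}$, the function $\widehat{Q_\tau}$ is negligible and $H-E$ is elliptic. The elliptic estimate for the Dirichlet problem shows that $\widehat{v_\tau^\pm}$ is negligible there, after increasing $C$. At the points where $\hat v$ is evaluated we have $X-E=-Z$, so $\cW''v_\tau^\pm$ is negligible. By \eqref{intertwine}, the functions
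\[
\tilde u^\pm=\int e^{it\tau}\beta_1(h\tau)\,\cW v_\tau^\pm\,d\tau
\]
satisfy the Dirichlet condition and solve $(\partial_t^2-\Delta)\tilde u^\pm=F$ in $x\ge0$, up to a negligible error.

\subsection{Identification of the solution}
We next locate $\tilde u^\pm$. The bound for $\widehat{v^\pm_\tau}$ confines them to $x=O(\delta)$. Write $e_k$, $\mathcal V$ and $F_\tau$ as oscillatory integrals in \eqref{vpm}. The $\tau$ derivative of the total phase is then $t+y+O(\delta^{1/2})$, by \eqref{Psi} and because $E,E_k=O(\delta)$. So $\tilde u^\pm$ is negligible unless $t+y=O(\delta^{1/2})$.

The $E$ derivative of the phase of $\cW$ forces $Y=\rho(y,0)+O(\delta^{1/2})$, and $\rho(y,0)$ has the sign of $-y$. On the other hand, $v_\tau^\pm$ is negligible for $\pm Y\le-C\delta$. Hence $\tilde u^\pm$ is negligible for $\pm t\le-C\delta^{1/2}$.

Fix $T_0$ small compared with the neighborhood in Theorem \ref{MT}, and take $\delta^{1/2}\ll T_0$. For $|t|\le T_0$, the functions $\tilde u^\pm$ are then negligible outside a compact subset of the region where we work. The energy inequality, started at $t=\mp T_0$, shows that $\tilde u^\pm-u^\pm$ is negligible for $|t|\le T_0$.

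In $v_\tau^+-v_\tau^-$ the integral in \eqref{vpm} extends over all $Y'$. Applying $\cW$, we find that, up to a constant factor and a negligible error,
\[
u=\sum_k\int e^{it\tau}G(\cdot,\tau,E_k)\,\tau^{-1}\langle F_\tau,G^\flat(\cdot,\tau,E_k)\rangle\,\frac{\tau^{2/3}\beta_1(h\tau)}{\Ai'(-\omega_k)^2}\,d\tau,
\]
where $G^\flat=\mathcal V^*G_0$. The operator $\mathcal V^*$ has the same phase as $\cW$, and the Fourier transform of $G_0$ in $X$ is a multiple of $e^{i(YE+\Xi^3/3-\Xi E)/\hbar}$. Hence $G^\flat$ is an Airy wave.

Take adjoints in \eqref{intertwine}. We have $P_0G_0=0$, and the symbols of $\cW''$ vanish to infinite order on the characteristic set $\Xi^2=Z$. It follows that $PG^\flat$ is negligible near the microsupport of $f$. By \eqref{Fhat},
\[
F_\tau=2i\tau f+Pf',
\]
where $f'$ is polynomially bounded and microlocalized where $f$ is. Therefore $\tau^{-1}\langle F_\tau,G^\flat\rangle=2i\langle f,G^\flat\rangle$, up to a negligible error. Taking $G^\sharp$ to be a constant multiple of $G^\flat$, cut off to $|x|+|y|+|E|\lesssim\delta$, we obtain \eqref{P}. \qed

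\begin{thebibliography}{99}

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020), 403--433.

\bibitem{BSS} M. D. Blair, H. F. Smith and C. D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 1817--1829.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{CD} E. J. Cand\`es and L. Demanet, \emph{The curvelet representation of wave propagators is optimally sparse}, Comm. Pure Appl. Math. \textbf{58} (2005), 1472--1528.

\bibitem{GLMX} C. Gao, B. Liu, C. Miao and Y. Xi, \emph{Square function estimates and local smoothing for Fourier integral operators}, Proc. Lond. Math. Soc. \textbf{126} (2023), 1923--1960.

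\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020), 551--581.

\bibitem{HPR} A. Hassell, P. Portal and J. Rozendaal, \emph{Off-singularity bounds and Hardy spaces for Fourier integral operators}, Trans. Amer. Math. Soc. \textbf{373} (2020), 5773--5832.

\bibitem{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. \textbf{144} (2022), 1601--1639.

\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau and F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains II: the general case}, Ann. PDE \textbf{9} (2023); arXiv:1605.08800.

\bibitem{ILP} O. Ivanovici, G. Lebeau and F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case}, Ann. of Math. \textbf{180} (2014), 323--380.

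\bibitem{Mel} R. B. Melrose, \emph{Equivalence of glancing hypersurfaces}, Invent. Math. \textbf{37} (1976), 165--191.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 2026.

\bibitem{Per} J. C. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. \textbf{36} (1980), 114--145.

\bibitem{RS} J. Rozendaal and R. Schippa, \emph{Local smoothing for rough wave equations}, arXiv:2608.01440.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991), 231--251.

\bibitem{Smi} H. F. Smith, \emph{A Hardy space for Fourier integral operators}, J. Geom. Anal. \textbf{8} (1998), 629--653.

\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. \textbf{198} (2007), 107--153.

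\bibitem{Sog} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. \textbf{104} (1991), 349--376.

\bibitem{Wol} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. \textbf{10} (2000), 1237--1288.

\bibitem{Rough} \emph{Local smoothing for wave equations with rough coefficients}, preprint, arXiv:2612.42675.

\bibitem{Clusters} \emph{Sharp $L^p$ bounds for spectral clusters on compact manifolds with boundary}, preprint, arXiv:2612.43610.

\end{thebibliography}

\end{document}
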